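\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Seg}{\mathrm{Seg}}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\one}{\mathbf 1}
\newcommand{\conn}{\leftrightarrow}

\title{Effective Conductance and the Two-Dimensional Arboreal Gas}
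\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound connection probabilities in the arboreal gas, the random forest with weight $\beta$ per edge, by effective conductances. The bound holds in every finite network, and remains true when all trees that avoid the two sets to be connected are removed from the network. We use it to prove that connection probabilities on $\Z^2$ decay exponentially for \emph{every} $\beta<\infty$, with correlation length at most $e^{C(1+\beta)}$. This confirms a prediction of Caracciolo, Jacobsen, Saleur, Sokal and Sportiello, and improves the polynomial bound of Bauerschmidt, Crawford, Helmuth and Swan. Exponential decay also holds on every bounded degree graph rough-isometric to $\Z^2$.

Finally, we show that the arboreal gas on $\Z^2$ has an infinite-volume limit that does not depend on the boundary conditions. In particular, the uniform forest and the uniform connected subgraph of a large square box both converge.
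\end{abstract}

\maketitle

\section{Introduction}

The \textbf{arboreal gas} with parameter $\beta>0$ on a finite graph $G=(V,E)$ is the random acyclic set of edges $F\subseteq E$ chosen with probability proportional to $\beta^{|F|}$. Equivalently, it is Bernoulli bond percolation with parameter $\beta/(1+\beta)$ conditioned to have no cycles. When $\beta=1$ it is the uniform measure on all forests in $G$, and as $\beta\to\infty$ on a connected graph it converges to the \textbf{uniform spanning tree}. It is also a $q\to0$ limit of the random cluster model \cite{JSS}, and its connection probabilities are the correlation functions of a non-linear sigma model, known as the $OSp(1|2)$ or $\mathbb H^{0|2}$ model \cite{CJSSS,BCHS}. We refer to \cite{BH} for a survey.

Uniform spanning trees, and the uniform spanning forests that are their infinite-volume limits, are well understood because they can be studied through electrical networks and random walks \cite{Pem,Wil,BLPS,LP}. Estimates on effective conductance control the recurrence and the number of ends of the trees of the wired forest \cite{Mor,LMS}. In Hutchcroft's interlacement Aldous-Broder algorithm \cite{Hut}, the rate at which a path of the forest is hit, and so may be broken, is exactly its capacity.

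Far less is known when $\beta$ is finite. The model is not determinantal and has no known analogue of Wilson's algorithm. It does not satisfy the FKG inequality, and the negative correlation of its edges is a long-standing conjecture \cite{Kahn,GW}. Bauerschmidt, Crawford and Helmuth \cite{BCH} used the renormalization group to prove that there are infinite trees on $\Z^d$ when $d\geq3$ and $\beta$ is large. Halberstam and Hutchcroft \cite{HH} proved that, in a translation-invariant Gibbs measure, the infinite trees form the wired uniform spanning forest of the graph that they span. They deduced that these trees are one-ended, and that there is at most one of them when $d\leq4$.

In two dimensions the predicted behaviour is quite different. Caracciolo, Jacobsen, Saleur, Sokal and Sportiello \cite{CJSSS} observed that the sigma model is perturbatively asymptotically free. This predicts that connection probabilities decay exponentially however large $\beta$ is, with a correlation length that grows exponentially in $\beta$. It is the analogue for forests of Polyakov's mass gap prediction for the planar Heisenberg model \cite{Pol}.

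In this paper we prove that exponential decay does hold for every $\beta$. The proof rests on an inequality that brings electrical methods to bear on the arboreal gas at finite $\beta$, and which we state for general networks. A \textbf{finite network} is a finite graph $G=(V,E)$, possibly disconnected and possibly with loops and multiple edges, together with \textbf{conductances} $c:E\to[0,\infty)$. The arboreal gas on a network gives each forest $F$ a probability proportional to $w(F)=\prod_{e\in F}c(e)$, so that the model above is the case $c\equiv\beta$. We call the edges of $F$ \textbf{open}, and write $A\conn B$ if an open path joins the vertex sets $A$ and $B$. We write $\cC_G(A,B)$ for the effective conductance between $A$ and $B$, and $G[W]$ for the subnetwork induced by $W\subseteq V$.

\begin{thm}[Conductance inequality]\label{thm:cond}
Let $F$ be the arboreal gas on a finite network $G$, let $A$ and $B$ be disjoint sets of vertices, and let $J$ be the set of vertices that are joined to $A\cup B$ by an open path, including the vertices of $A\cup B$ themselves. Then
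\[
\P(A\conn B\mid J)\leq 4\,\cC_{G[J]}(A,B).
\]
In particular, $\P(A\conn B)\leq4\,\cC_G(A,B)$.
\end{thm}

The unconditional bound is reminiscent of Lyons's capacity bound for percolation on trees \cite{Lyo}. The conditional bound is much stronger, since it can be fed back into itself. To see how, let $A$ and $B$ be the inside and outside of a square annulus of radii $n$ and $2n$ in $\Z^2$. Then $\cC_G(A,B)$ is of order $\beta$, and the unconditional bound says nothing when $\beta$ is large. However, $\cC_{G[J]}(A,B)$ is at most a constant times $\beta$ times the density of $J$ in the middle third of the annulus. By the unconditional bound, the expectation of this density is $O(\beta/\log n)$. The annulus is therefore crossed with probability $O(\beta^2/\log n)$, whatever the boundary conditions are, and exponential decay follows from a Peierls argument. Iterating this idea gives a bound on the correlation length that is exponential in $\beta$.

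\section{Applications}

\subsection{Exponential decay}

We write $\|\cdot\|$ for the $\ell^\infty$ norm and $\Lambda_n(x)$ for the box of radius $n$ around $x$ in $\Z^2$, with $\Lambda_n=\Lambda_n(0)$. A \textbf{boundary condition} on a finite graph $G$ is a partition $\xi$ of its vertices, and a vertex is \textbf{wired} if its class is not a singleton. We write $\P^\xi_{G,\beta}$ for the law of the arboreal gas on the graph obtained by identifying each class to a point, and omit $\xi$ if no vertex is wired. Open paths are always paths in $G$ itself.

\begin{thm}\label{thm:main}
There is a universal constant $C$ such that the following holds with $L(\beta)=e^{C(1+\beta)}$. For every $\beta>0$, every finite subgraph $G$ of $\Z^2$, and all vertices $x$ and $y$ of $G$,
\[
\P_{G,\beta}(x\conn y)\leq3\exp\left(-\frac{\|x-y\|}{L(\beta)}\right).
\]
More generally, if $n\geq1$ and $\xi$ wires no vertex of $\Lambda_{n-1}(x)$, then the $\P^\xi_{G,\beta}$-probability that $x$ is joined to a vertex at distance $n$ from $x$ is at most $3e^{-n/L(\beta)}$.
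\end{thm}

For $\beta<1$, exponential decay follows from the domination of the arboreal gas by subcritical percolation. For large $\beta$, the best previous bound that we know of is that of Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS}. They used a Mermin--Wagner argument for the sigma model to prove that $\P_{G,\beta}(x\conn y)$ decays at least polynomially, with an exponent of order $1/(1+\beta)$, and left exponential decay as an open problem. Since the connection probability is the two-point function of the $\mathbb H^{0|2}$ model, Theorem~\ref{thm:main} gives exponential decay of this two-point function at every positive temperature.

The correlation length is predicted in \cite{CJSSS} to be $e^{2\pi\beta/3}$ up to a power of $\beta$. Thus $\log L(\beta)$ has the predicted order. Our constant $C$ is far from $2\pi/3$, and we do not prove a lower bound.

\subsection{Recurrent graphs and rough isometries}

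A \textbf{limiting arboreal gas} on an infinite, locally finite network $G$ is a subsequential weak limit of arboreal gases on an exhaustion of $G$ by finite subnetworks, with boundary conditions that wire each given vertex only finitely often. The \textbf{capacity} $\Capa(K)$ of a finite set of vertices $K$ is the infimum of $\cC_G(K,V\setminus W)$ over finite sets $W\supseteq K$.

\begin{corollary}\label{cor:rec}
In every limiting arboreal gas on an infinite, locally finite network, each finite set $K$ meets an infinite tree with probability at most $4\,\Capa(K)$. In particular, if the network is recurrent then all trees are finite almost surely.
\end{corollary}

The proof of Theorem~\ref{thm:main} uses neither planarity nor symmetry, and gives the following.

\begin{corollary}\label{cor:rough}
Let $G$ be a connected, bounded degree graph that is rough-isometric to $\Z$ or $\Z^2$. For every $\beta>0$ there are positive constants $c$ and $C$ such that
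\[
\P_{H,\beta}(x\conn y)\leq Ce^{-c\,d_G(x,y)}
\]
for every finite subgraph $H$ of $G$ and all vertices $x$ and $y$ of $H$.
\end{corollary}

This applies to every infinite recurrent transitive graph, since each such graph is rough-isometric to $\Z$ or $\Z^2$ \cite[\S5]{Woe}. It applies in particular to the slabs $\Z^2\times\{1,\ldots,k\}^{d-2}$. These therefore have exponential decay for all $\beta$ and $k$, although $\Z^d$ has a percolation transition when $d\geq3$ \cite{BCH}.

\subsection{The infinite-volume limit}

For uniform spanning trees, the existence of infinite-volume limits is a consequence of negative correlation. Lacking this, work on the arboreal gas has dealt with subsequential limits or Gibbs measures \cite{GW,BCHS,HH}. Exponential decay of connection probabilities does not settle the matter by itself, since the model is not monotone. Our last result combines Theorem~\ref{thm:main} with a spectral gap estimate.

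\begin{thm}\label{thm:limit}
For every $\beta>0$ there are a probability measure $\P_\beta$ on forests in $\Z^2$ and positive constants $c$ and $C$ such that the following holds. Let $r\geq1$, let $G$ be a finite subgraph of $\Z^2$ containing all edges of $\Lambda_{6r}$, and let $\xi$ wire no vertex of $\Lambda_{6r}$. Then
\[
\left|\E^\xi_{G,\beta}f-\E_\beta f\right|\leq C\exp\left(-c\,r^{1/4}\right)
\]
for every function $f$ with $|f|\leq1$ that depends only on the edges of $\Lambda_r$.
\end{thm}

Thus $\P_\beta$ is the only limiting arboreal gas on $\Z^2$ with parameter $\beta$, and in particular it is invariant under all symmetries of the lattice. By Theorem~\ref{thm:main}, the diameter of the tree of the origin has an exponential tail under $\P_\beta$. Taking $\beta=1$ shows that the uniform forest of $\Lambda_n$ converges as $n\to\infty$. So does the uniform connected spanning subgraph of $\Lambda_n$, since the dual edges crossing its missing edges form a uniform forest in a dual box with wired boundary.

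\section{Background and definitions}

\subsection{Networks}

Let $G=(V,E)$ be a finite network. We write $e^-$ and $e^+$ for the endpoints of an edge $e$. The \textbf{energy} of $h:V\to\R$ is
\[
\cE_G(h)=\sum_{e\in E}c(e)\left(h(e^+)-h(e^-)\right)^2,
\]
and $\cC_G(A,B)$ is the minimum energy of a function that equals $0$ on $A$ and $1$ on $B$. It does not increase when edges are deleted. If $\rho:E\to[0,\infty)$ gives length at least $1$ to every path from $A$ to $B$, then
\begin{equation}\label{eq:extremal}
\cC_G(A,B)\leq\sum_{e\in E}c(e)\rho(e)^2.
\end{equation}
Indeed, it suffices to let $h$ be the minimum of $1$ and the $\rho$-distance from $A$. See \cite[Chapter 2]{LP} for further background.

Suppose now that all conductances are positive and that $S\subseteq V$ meets every component of $G$. A forest, regarded as a spanning subgraph, is \textbf{$S$-rooted} if each of its trees contains exactly one vertex of $S$. Let $Z(S)$ be the total weight of the $S$-rooted forests. For distinct $x,y\in S$, let $Z_{xy}(S)$ be the total weight of the forests in which one tree meets $S$ in $\{x,y\}$ and every other tree contains exactly one vertex of $S$. The next lemma is a form of Kirchhoff's classical formula for the response matrix of a network (see e.g.\ \cite{KW}).

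\begin{lem}\label{lem:kirchhoff}
For every $h:V\to\R$,
\[
\sum_{\{x,y\}\subseteq S}Z_{xy}(S)\left(h(x)-h(y)\right)^2\leq Z(S)\,\cE_G(h).
\]
\end{lem}

\begin{proof}
Let $H_z(y)$ be the probability that the random walk on $G$ started at $z$ first visits $S$ at $y$. By Wilson's algorithm \cite{Wil}, the $S$-rooted forests in which $z$ lies in the tree of $y$ have total weight $H_z(y)Z(S)$. Deleting the first edge of the path from $x$ to $y$ is a bijection from the forests counted by $Z_{xy}(S)$ to the pairs consisting of an edge from $x$ to some vertex $z$ and an $S$-rooted forest in which $z$ lies in the tree of $y$. Hence
\[
Z_{xy}(S)=Z(S)k(x,y),\qquad\text{where }k(x,y)=\sum_{e:\,e^-=x}c(e)H_{e^+}(y)
\]
and the sum is over oriented edges. In particular, $k$ is symmetric. Let $\tilde h(z)=\sum_{y\in S}H_z(y)h(y)$ be the harmonic extension of $h|_S$. Summation by parts gives
\[
\cE_G(\tilde h)=\sum_{x\in S}h(x)\sum_{y\in S\setminus\{x\}}k(x,y)\left(h(x)-h(y)\right)=\sum_{\{x,y\}\subseteq S}k(x,y)\left(h(x)-h(y)\right)^2,
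\]
and $\cE_G(\tilde h)\leq\cE_G(h)$ by the Dirichlet principle.
\end{proof}

\subsection{Boundary conditions}

Given a partition $\xi$ of $V$, we write $G/\xi$ for the network in which each class is identified to a point. We write $\P^\xi_G$ for the law of the arboreal gas on $G/\xi$, regarded as a random subset of $E$. The following \textbf{spatial Markov property} is immediate from the definition. If $E'\subseteq E$, then the conditional law of $F\setminus E'$ given $F\cap E'$ is $\P^{\xi'}_{G'}$, where $G'=(V,E\setminus E')$ and $\xi'$ is obtained from $\xi$ by merging classes along the edges of $F\cap E'$. We also have
\begin{equation}\label{eq:finiteenergy}
\P_G^\xi(e\notin F)\geq\frac1{1+c(e)},
\end{equation}
because removing an edge from a forest leaves a forest.

\subsection{Charts and annuli}\label{sec:charts}

Let $b>0$. A \textbf{$b$-chart} on a network $G$ is a map $\phi:V\to\Z^2$ with the following two properties.
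\begin{enumerate}
\item $\|\phi(e^+)-\phi(e^-)\|\leq1$ for every edge $e$.
\item For every $z\in\Z^2$, the edges with an endpoint in $\phi^{-1}(z)$ have total conductance at most $b$.
\end{enumerate}
For example, the identity is a $4\beta$-chart on any subgraph of $\Z^2$ with conductances at most $\beta$. Given a chart and $z\in\Z^2$, we write
\[
\Lambda_n(z)=\{v\in V:\|\phi(v)-z\|\leq n\},\qquad O_n(z)=\{v\in V:\|\phi(v)-z\|\geq n\}.
\]
For integers $0\leq m<n$, we think of $\Lambda_m(z)$ and $O_n(z)$ as the two sides of an annulus, which we denote by $(z,m,n)$. We associate the following objects with it.
\begin{itemize}
\item The \textbf{crossing event} $\Cr_{m,n}(z)=\{\Lambda_m(z)\conn O_n(z)\}$.
\item The set $J_{m,n}(z)$ of vertices joined to $\Lambda_m(z)\cup O_n(z)$ by an open path.
\item The random conductance $\cC_{m,n}(z)=\cC_{G[J_{m,n}(z)]}(\Lambda_m(z),O_n(z))$.
\end{itemize}
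All three are determined by the states of the edges that have both endpoints in $\Lambda_n(z)$ but do not have both endpoints in $\Lambda_m(z)$. A boundary condition is \textbf{compatible} with $(z,m,n)$ if each of its non-singleton classes is contained in $\Lambda_m(z)$ or is contained in $O_n(z)$.

\section{The conductance inequality}

In this section we prove Theorem~\ref{thm:cond}. Loops and edges of conductance zero play no role, and we delete them. The starting point is that a part of the arboreal gas becomes a uniform spanning forest after suitable conditioning, an observation that is also central to \cite{HH}. Here we condition on the paths of $F$ between vertices of $A\cup B$, and ask how costly it is to add one more such path.

Fix a set $\Sigma\subseteq V$ of \textbf{terminals} that meets every component of $G$. Let $\mathcal F$ be the set of forests in which every vertex is joined to a terminal. A \textbf{skeleton} is an acyclic subgraph $K$ of $G$ that contains every terminal, and in which every other vertex has degree at least two. Each component of a skeleton contains a terminal, and each of its edges lies on a simple path in it between two terminals. The skeleton $K(F)$ of a forest $F\in\mathcal F$ is the union of $\Sigma$ with all simple paths in $F$ between two terminals.

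\begin{lem}\label{lem:decomp}
For each skeleton $K$, the map $F\mapsto F\setminus E(K)$ is a bijection from $\{F\in\mathcal F:K(F)=K\}$ to the set of $V(K)$-rooted forests. Consequently
\[
\sum_{F\in\mathcal F}w(F)=\sum_Kw(K)Z(V(K)).
\]
\end{lem}

\begin{proof}
Suppose that $K(F)=K$. Every tree of $F\setminus E(K)$ meets $V(K)$, since every vertex is joined to a terminal in $F$. If one such tree met $V(K)$ twice, it would contain a path $Q$ whose endpoints, and no other vertices, lie in $K$. As $F$ is acyclic, these endpoints would lie in different components of $K$. Then $Q$ would extend to a simple path in $F$ between two terminals, contradicting the definition of $K(F)$.

Conversely, adding a $V(K)$-rooted forest to $K$ attaches one tree to each vertex of $K$, and these trees contain no terminals apart from possibly their roots. The result is an element of $\mathcal F$ with skeleton $K$.
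\end{proof}

A \textbf{node} of a skeleton $K$ is a vertex that is a terminal or has degree at least three in $K$. A \textbf{segment} is a path in $K$ between two distinct nodes that has no node in its interior. The segments partition the edges of $K$. We write $\Seg(K)$ for the set of segments, and $\sigma^-,\sigma^+$ for the endpoints of a segment $\sigma$.

\begin{prop}\label{prop:segments}
For every $h:V\to\R$,
\[
\sum_{F\in\mathcal F}w(F)\sum_{\sigma\in\Seg(K(F))}\left(h(\sigma^+)-h(\sigma^-)\right)^2\leq\cE_G(h)\sum_{F\in\mathcal F}w(F).
\]
\end{prop}

\begin{proof}
Let $F\in\mathcal F$, let $K=K(F)$, and let $\sigma\in\Seg(K)$ have endpoints $x$ and $y$. Form $K'$ by deleting from $K$ the edges and interior vertices of $\sigma$. Then $K'$ is a skeleton: no terminal has been deleted, and if $x$ or $y$ is not a terminal then its degree is still at least two.

Let $F'=F\setminus E(K')$. By Lemma~\ref{lem:decomp}, $F'$ is the union of $\sigma$ and a $V(K)$-rooted forest. Hence one tree of $F'$ meets $V(K')$ in $\{x,y\}$, and every other tree contains exactly one vertex of $V(K')$. That is, $F'$ is one of the forests counted by $Z_{xy}(V(K'))$.

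We have $w(F)=w(K')w(F')$. The map $(F,\sigma)\mapsto(K',F')$ is injective, since $F=E(K')\cup F'$ and $\sigma$ is the path from $x$ to $y$ in $F'$. The left-hand side of the claimed inequality is therefore at most
\[
\sum_{K'}w(K')\sum_{\{x,y\}\subseteq V(K')}Z_{xy}(V(K'))\left(h(x)-h(y)\right)^2\leq\cE_G(h)\sum_{K'}w(K')Z(V(K')),
\]
where we used Lemma~\ref{lem:kirchhoff}. Now apply Lemma~\ref{lem:decomp}.
\end{proof}

A path from $A$ to $B$ may consist of many short segments, and so contribute very little to the sum in Proposition~\ref{prop:segments}. In that case, however, it has many side branches, and these must also reach $A$ or $B$. The next lemma shows that they make up the deficit.

\begin{lem}\label{lem:tree}
Let $T$ be a finite tree with unit conductances in which every vertex that is not a leaf has degree at least three. Suppose that $h$ takes only the values $0$ and $1$ on the leaves of $T$, and that it takes both. Then $\cE_T(h)\geq1/4$.
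\end{lem}

\begin{proof}
Root $T$ at a leaf $a$ with $h(a)=0$. If $v$ is a child of $u$, the \emph{branch} at $v$ consists of the edge $uv$, the vertex $v$ and all descendants of $v$. Within this branch, the effective resistance from $u$ to the set of leaves below $u$ is at most $2$. This follows by induction: the resistance is $1$ if $v$ is a leaf, and otherwise $v$ has at least two children and the resistance is at most $1+2/2$.

If $h=1$ on all leaves other than $a$, it follows that $\cE_T(h)\geq1/2$. Otherwise, let $u\neq a$ be a vertex, as far from $a$ as possible, whose descendant leaves carry both values. Then $h$ is constant on the leaves of the branch at each child of $u$. It equals $0$ for one of these branches and $1$ for another. These two branches in series have resistance at most $4$, so that $\cE_T(h)\geq1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Let $\Sigma=A\cup B$, and let $W$ be a set with $\P(J=W)>0$. The event $\{J=W\}$ says that no edge between $W$ and $V\setminus W$ is open, and that every vertex of $W$ is joined to $\Sigma$ by an open path in $G[W]$. Given this event, the restriction of $F$ to $G[W]$ is therefore distributed proportionally to $w$ on the set $\mathcal F$ associated with $G[W]$ and $\Sigma$. Let $h:W\to\R$ equal $0$ on $A$ and $1$ on $B$, and have energy $\cC_{G[W]}(A,B)$. Writing $K$ for the skeleton of the restricted forest, Proposition~\ref{prop:segments} gives
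\begin{equation}\label{eq:segexp}
\E\Bigg[\sum_{\sigma\in\Seg(K)}\left(h(\sigma^+)-h(\sigma^-)\right)^2\,\Bigg|\,J=W\Bigg]\leq\cC_{G[W]}(A,B).
\end{equation}

Suppose that $A\conn B$. Then $K$ contains a path from $A$ to $B$ with no terminal in its interior. Replace each segment of $K$ by a single edge, and then split each terminal into separate leaves, one for each incident edge. The path survives this operation, and the component containing it satisfies the hypotheses of Lemma~\ref{lem:tree}. Thus the sum in \eqref{eq:segexp} is at least $1/4$ on the event $\{A\conn B\}$, and the first claim follows from Markov's inequality. The second follows since $\cC_{G[J]}(A,B)\leq\cC_G(A,B)$.
\end{proof}

The theorem also holds under $\P^\xi_G$, provided that each non-singleton class of $\xi$ is contained in $A$ or in $B$. Indeed, passing from $G$ to $G/\xi$ then changes neither the event $\{A\conn B\}$, nor the set $J$, nor the conductances. In the notation of Section~\ref{sec:charts}, this gives
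\begin{equation}\label{eq:crossing}
\P^\xi_G(\Cr_{m,n}(z))\leq4\,\E^\xi_G\,\cC_{m,n}(z)\qquad\text{whenever $\xi$ is compatible with }(z,m,n).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:rec}]
Let $W\supseteq K$ be finite. Sufficiently far along the exhaustion, no vertex of $W$ is wired, and so $K$ is joined to $V\setminus W$ with probability at most $4\,\cC_G(K,V\setminus W)$. This event depends on finitely many edges, so the bound passes to the limit. Take the infimum over $W$. In a recurrent network every finite set has capacity zero.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:rough}}

Both results are special cases of the following theorem.

\begin{thm}\label{thm:chart}
There is a universal constant $C$ such that the following holds. Let $G$ be a finite network with a $b$-chart, let $z\in\Z^2$ and $n\geq1$, and suppose that $\xi$ wires no vertex of $\Lambda_{n-1}(z)$. Then
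\[
\P^\xi_G\left(\Lambda_0(z)\conn O_n(z)\right)\leq3\exp\left(-n\,e^{-C(1+b)}\right).
\]
\end{thm}

Fix $b>0$ for the rest of the section. The quantity that we renormalize is
\[
a_\ell=\sup\E^\xi_G\,\cC_{\ell,2\ell}(z),
\]
where the supremum is over all finite networks $G$ with a $b$-chart, all $z\in\Z^2$, and all $\xi$ compatible with $(z,\ell,2\ell)$. Using the indicator of $O_2(z)$ as a test function, we see that
\begin{equation}\label{eq:base}
a_1\leq9b.
\end{equation}

\subsection{Gluing annuli}

We first bound the conductance of a large annulus by those of small annuli inside it. For $j\geq1$, let $Y_j$ be the set of points $y\in z+\ell\Z^2$ with $\|y-z\|=j\ell$, so that $|Y_j|=8j$.

\begin{lem}\label{lem:glue}
Let $I$ be a set of integers such that $m+2\ell\leq j\ell\leq n-2\ell$ for every $j\in I$, and let $(s_j)_{j\in I}$ be non-negative numbers with sum $1$. Then, for every configuration $F$,
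\[
\cC_{m,n}(z)\leq25\sum_{j\in I}s_j^2\sum_{y\in Y_j}\cC_{\ell,2\ell}(y)\,\one\left(\Lambda_\ell(y)\cap J_{m,n}(z)\neq\emptyset\right).
\]
Moreover, a boundary condition compatible with $(z,m,n)$ is compatible with $(y,\ell,2\ell)$ for every $y$ appearing in this sum.
\end{lem}

\begin{proof}
Write $J=J_{m,n}(z)$. For $j\in I$ and $y\in Y_j$ we have $\Lambda_m(z)\cup O_n(z)\subseteq O_{2\ell}(y)$. This proves the claim about boundary conditions, and shows that $J\subseteq J_{\ell,2\ell}(y)$.

Let $h_y$ be a function on $J_{\ell,2\ell}(y)$ that equals $0$ on $\Lambda_\ell(y)$ and $1$ on $O_{2\ell}(y)$, and has energy $\cC_{\ell,2\ell}(y)$. Let $\chi_y$ be the indicator in the statement. For each edge $e$ of $G[J]$, put
\[
\rho(e)=\sum_{j\in I}\sum_{y\in Y_j}s_j\chi_y\left|h_y(e^+)-h_y(e^-)\right|.
\]
Consider a path in $G[J]$ from $\Lambda_m(z)$ to $O_n(z)$. For each $j\in I$ it visits a vertex $v$ with $\|\phi(v)-z\|=j\ell$, and this vertex lies in $\Lambda_\ell(y)$ for some $y\in Y_j$. For this $y$ we have $\chi_y=1$, and the path passes from a vertex with $h_y=0$ to a vertex with $h_y=1$. Its $\rho$-length is therefore at least $\sum_js_j=1$.

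The term of $\rho(e)$ indexed by $y$ vanishes unless $e^-\in\Lambda_{2\ell}(y)$, so at most $25$ terms are non-zero. The claim follows from \eqref{eq:extremal} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The recursion}

We apply Lemma~\ref{lem:glue} twice. The first application shows that a small box is unlikely to be joined to distant vertices. The second shows that most small boxes therefore carry no current across a large annulus.

\begin{lem}\label{lem:onearm}
Let $\ell\geq1$ and $K\geq10$ be integers. If $G$ has a $b$-chart and $\xi$ is compatible with $(z,2\ell,K\ell)$, then
\[
\P^\xi_G\left(\Cr_{2\ell,K\ell}(z)\right)\leq\frac{2400\,a_\ell}{\log K}.
\]
\end{lem}

\begin{proof}
Let $I=\{4,\ldots,K-2\}$ and $H=\sum_{j\in I}1/j$, so that $H\geq\log((K-1)/4)\geq\frac13\log K$. Apply Lemma~\ref{lem:glue} with $s_j=1/(jH)$, bounding each indicator by $1$. This gives
\[
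\E^\xi_G\,\cC_{2\ell,K\ell}(z)\leq25\sum_{j\in I}\frac{8j}{j^2H^2}\,a_\ell=\frac{200\,a_\ell}{H}\leq\frac{600\,a_\ell}{\log K}.
\]
The claim follows from \eqref{eq:crossing}.
\end{proof}

\begin{prop}\label{prop:recursion}
There is a universal constant $C_0$ such that, for all integers $\ell\geq1$ and $K\geq10$,
\[
a_{4K\ell}\leq\frac{C_0\,a_\ell^2}{\log K}.
\]
\end{prop}

\begin{proof}
Let $m=4K\ell$ and $n=8K\ell$, and let $\xi$ be compatible with $(z,m,n)$. We apply Lemma~\ref{lem:glue} with $I=\{5K,\ldots,7K-1\}$ and $s_j=1/(2K)$. For $j\in I$ and $y\in Y_j$ we have
\begin{equation}\label{eq:far}
\Lambda_m(z)\cup O_n(z)\subseteq O_{K\ell}(y).
\end{equation}
Thus, if $\Lambda_\ell(y)$ meets $J_{m,n}(z)$, then $\Cr_{2\ell,K\ell}(y)$ occurs.

Condition on the states of all edges with both endpoints in $\Lambda_{2\ell}(y)$. This determines $\cC_{\ell,2\ell}(y)$, while $\Cr_{2\ell,K\ell}(y)$ depends only on the remaining edges. By the spatial Markov property, these form an arboreal gas on a network with a $b$-chart. Each non-singleton class of the new boundary condition is either contained in $\Lambda_{2\ell}(y)$, or is a class of $\xi$ and hence contained in $O_{K\ell}(y)$ by \eqref{eq:far}. Lemma~\ref{lem:onearm} therefore applies conditionally, and gives
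\[
\E^\xi_G\left[\cC_{\ell,2\ell}(y)\,\one\left(\Cr_{2\ell,K\ell}(y)\right)\right]\leq\frac{2400\,a_\ell}{\log K}\,\E^\xi_G\,\cC_{\ell,2\ell}(y)\leq\frac{2400\,a_\ell^2}{\log K}.
\]
Since $\sum_{j\in I}s_j^2|Y_j|\leq28$, the claim holds with $C_0=25\cdot28\cdot2400$.
\end{proof}

\begin{corollary}\label{cor:scale}
For every $\eta\in(0,1)$ there is a constant $C_\eta$, not depending on $b$, such that $4a_\ell\leq\eta$ for some $\ell\leq e^{C_\eta(1+b)}$.
\end{corollary}

\begin{proof}
Let $t=9b+1$, and define
\[
K_i=\left\lceil10+\exp\left(2C_0t2^{-i}\right)\right\rceil,\qquad\ell_0=1,\qquad\ell_{i+1}=4K_i\ell_i.
\]
By \eqref{eq:base}, Proposition~\ref{prop:recursion} and induction, $a_{\ell_i}\leq t2^{-i}$ for every $i\geq0$. Thus $4a_{\ell_N}\leq\eta$ for $N=\lceil\log_2(4t/\eta)\rceil$. Since $4K_i\leq48\exp(2C_0t2^{-i})$, we have $\log\ell_N\leq4C_0t+N\log48$, which is at most $C_\eta(1+b)$.
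\end{proof}

\subsection{The Peierls argument}

\begin{proof}[Proof of Theorem~\ref{thm:chart}]
Let $\eta=(8e)^{-25}$, and let $\ell$ be given by Corollary~\ref{cor:scale}. By \eqref{eq:crossing}, each annulus $(y,\ell,2\ell)$ is crossed with probability at most $\eta$ under every compatible boundary condition. Let $k=\lfloor n/\ell\rfloor-2$, and suppose for now that $k\geq1$.

Partition $\Z^2$ into the cells $y+[0,\ell)^2$, where $y\in z+\ell\Z^2$. Suppose that there is an open path from $\Lambda_0(z)$ to $O_n(z)$. List the cells visited by its image under $\phi$, and erase the loops from this list. The first $k+1$ entries give distinct points $z=y_0,y_1,\ldots,y_k$ of $z+\ell\Z^2$ with $\|y_i-y_{i-1}\|=\ell$, such that the path meets each $\Lambda_\ell(y_i)$. Since $\|y_i-z\|\leq k\ell$, we have $\Lambda_{2\ell-1}(y_i)\subseteq\Lambda_{n-1}(z)$. Hence $\Cr_{\ell,2\ell}(y_i)$ occurs for every $i$, and no vertex of $\Lambda_{2\ell-1}(y_i)$ is wired.

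There are at most $8^k$ possible sequences $(y_i)$. In each of them, at least $k/25$ of the points are congruent modulo $5\ell\Z^2$, and the boxes $\Lambda_{2\ell}(y_i)$ around these points are pairwise disjoint. Conditioning on the edges in some of these boxes induces a boundary condition that is compatible with the annulus in each of the others. All of these annuli are therefore crossed with probability at most $\eta^{k/25}$. It follows that
\[
\P^\xi_G\left(\Lambda_0(z)\conn O_n(z)\right)\leq8^k\eta^{k/25}=e^{-k}\leq e^{3-n/\ell}.
\]
This bound also holds when $k\leq0$, since it then exceeds $1$. Every probability is at most its own cube root, so we may replace the bound by $3e^{-n/(3\ell)}$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:chart} with the identity chart, $b=4\beta$ and $z=x$. For the first assertion, take $n=\|x-y\|$.
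\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rough}]
Let $\psi$ be a rough isometry from $G$ to $\Z^2$, or to $\Z\times\{0\}$. Choose an integer $M$ such that $\psi$ sends adjacent vertices to points at distance at most $M$, and define $\phi=\lfloor\psi/M\rfloor$ coordinatewise. There is a constant $C$ such that $d_G(x,y)\leq C\|\phi(x)-\phi(y)\|+C$ for all $x$ and $y$. Since $G$ has bounded degrees, the fibres of $\phi$ therefore have bounded size. Hence $\phi$ is a $b$-chart on every finite subgraph of $G$ with conductances $\beta$, for some $b$ depending only on $G$ and $\beta$. Apply Theorem~\ref{thm:chart}.
\end{proof}

\section{The infinite-volume limit}

In this section we prove Theorem~\ref{thm:limit}. The Glauber dynamics for the arboreal gas has a spectral gap on every network. Its updates are not local in general, but Theorem~\ref{thm:main} shows that on $\Z^2$ they are local with high probability. We can then use the standard argument that deduces decay of correlations from a spectral gap and finite speed of propagation (see e.g.\ \cite{Mar}).

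\subsection{The spectral gap}

Let $\mu$ be the law of the arboreal gas on a finite network, which may be of the form $G/\xi$. An edge $e$ is \textbf{addable} to a forest $F$ if $e\notin F$ and $F+e$ is a forest. Put $\alpha(F,e)=c(e)$ if $e$ is addable to $F$, and $\alpha(F,e)=0$ otherwise. The \textbf{Glauber dynamics} is the Markov chain on forests of positive weight with generator
\[
\cL f(F)=\sum_{e\in F}\left(f(F-e)-f(F)\right)+\sum_{e}\alpha(F,e)\left(f(F+e)-f(F)\right).
\]
It is irreducible and reversible with respect to $\mu$, and we write $P_t$ for its semigroup.

Spectral gap estimates for random forests are known from the theory of log-concave polynomials \cite{ALOV,BrH}, and we make no claim of novelty for the next lemma. We give a direct proof by the Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}.

\begin{lem}\label{lem:gap}
$\Var_\mu(P_tf)\leq e^{-2t}\,\Var_\mu(f)$ for every $f$ and every $t\geq0$.
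\end{lem}

\begin{proof}
Since $\mu(F+e)=c(e)\mu(F)$ when $e$ is addable to $F$, every function $\Phi$ satisfies
\begin{equation}\label{eq:ibp}
\mu\Big[\sum_{e\in F}\Phi(F-e,e)\Big]=\mu\Big[\sum_e\alpha(F,e)\Phi(F,e)\Big].
\end{equation}
Let $\alpha(F,e,e')=c(e)c(e')$ if $e$ and $e'$ are distinct edges outside $F$ and $F+e+e'$ is a forest, and let $\alpha(F,e,e')=0$ otherwise. Put $v_e(F)=f(F+e)-f(F)$. Then $-\cL f=U-W$, where
\[
U(F)=\sum_{e\in F}v_e(F-e),\qquad W(F)=\sum_e\alpha(F,e)v_e(F).
\]
By \eqref{eq:ibp}, the Dirichlet form is $\cD:=-\mu(f\cL f)=\mu[\sum_e\alpha(F,e)v_e(F)^2]$. The same identity gives
\begin{align*}
\mu(U^2)&=\cD+\mu\Big[\sum_{e,e'}\alpha(F,e,e')\,v_e(F+e')\,v_{e'}(F+e)\Big],\\
\mu(UW)&=\mu\Big[\sum_{e,e'}\alpha(F,e,e')\,v_e(F)\,v_{e'}(F+e)\Big].
\end{align*}
The second difference $D_{e,e'}(F)=v_e(F+e')-v_e(F)$ is symmetric in $e$ and $e'$. Expanding $(U-W)^2$, we obtain
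\begin{multline*}
\mu\left((\cL f)^2\right)=\cD+\mu\Big[\sum_{e,e'}\alpha(F,e,e')D_{e,e'}(F)^2\Big]\\
+\mu\Big[\sum_{e,e'}\big(\alpha(F,e)\alpha(F,e')-\alpha(F,e,e')\big)v_e(F)v_{e'}(F)\Big].
\end{multline*}
Two addable edges, possibly equal, contribute to the last sum exactly when they join the same two trees of $F$. That sum is therefore
\[
\sum_{\{T,T'\}}\Big(\sum_{e\text{ joining }T\text{ to }T'}c(e)v_e(F)\Big)^2\geq0,
\]
where $\{T,T'\}$ ranges over pairs of distinct trees. Thus $\mu((\cL f)^2)\geq-\mu(f\cL f)$ for every $f$. It follows that every non-zero eigenvalue of $-\cL$ is at least $1$.
\end{proof}

\subsection{Decay of correlations}

From now on, $c$ and $C$ denote positive constants that depend only on $\beta$.

\begin{lem}\label{lem:cov}
Let $G$ be a finite subgraph of $\Z^2$ with all conductances equal to $\beta$, let $\xi$ wire no vertex of $\Lambda_{6r}$, and let $\mu=\P_G^\xi$. Let $f$ depend only on the edges of $\Lambda_r$, and let $g$ depend only on a single edge with an endpoint $x$ satisfying $\|x\|=4r$. If $|f|,|g|\leq1$, then
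\[
|\Cov_\mu(f,g)|\leq C\exp\left(-c\,r^{1/4}\right).
\]
\end{lem}

\begin{proof}
We may assume that $r$ is large. Give each edge an independent Poisson clock of rate $1+\beta$, and mark each ring independently as a \emph{deletion} with probability $1/(1+\beta)$ and as an \emph{insertion} otherwise. At a deletion the edge is closed, and at an insertion it is opened if it is addable in $G/\xi$. Starting from $F_0\sim\mu$, this defines the stationary Glauber dynamics $(F_s)_{s\geq0}$.

Let $Q_1=\Lambda_{2r}$ and $Q_2=\Lambda_r(x)$, which are disjoint. For $i=1,2$, let $(F^i_s)_{s\geq0}$ be the process that also starts from $F_0$ but uses only the rings of the edges of $Q_i$, and let $P^i_t$ be its semigroup. Fix $t>0$, and put
\[
\delta=\P\left(f(F_t)\neq f(F^1_t)\right)+\P\left(g(F_t)\neq g(F^2_t)\right).
\]
The processes $F^1$ and $F^2$ are conditionally independent given $F_0$. Hence $\mu(fg)=\E[f(F_t)g(F_t)]$ is within $2\delta$ of $\mu(P^1_tf\cdot P_t^2g)$, which is in turn within $2\delta$ of $\mu(P_tf\cdot P_tg)$. By Lemma~\ref{lem:gap},
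\begin{equation}\label{eq:covbound}
|\Cov_\mu(f,g)|\leq4\delta+|\Cov_\mu(P_tf,P_tg)|\leq4\delta+e^{-2t}.
\end{equation}

It remains to bound $\delta$. Let $\ell=\lceil r^{1/4}\rceil$. Call a ring of an edge $e$ of $Q_1$ or $Q_2$ at time $s$ \emph{bad} if, in $F_{s-}$, an endpoint of $e$ is joined to a vertex at distance $\ell$ from it. No vertex within distance $\ell$ of such an endpoint is wired. By stationarity and Theorem~\ref{thm:main}, the expected number of bad rings before time $t$ is at most $Cr^2te^{-c\ell}$.

Measure the distance between edges by their midpoints. Suppose that an edge $e$ of $Q_i$ has a ring at time $s$ that is not bad, and that $F_{s-}$ and $F^i_{s-}$ agree on all edges within distance $2\ell$ of $e$. Then the trees of the endpoints of $e$ are the same in the two configurations and contain no wired vertex, so the two updates have the same outcome. In the absence of bad rings, a new disagreement at an edge of $Q_i$ can therefore only arise at a ring of that edge, and only if there is already a disagreement within distance $2\ell$.

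The edges on which $f$ depends are at distance at least $r/2$ from all edges outside $Q_1$, and likewise for $g$ and $Q_2$. Suppose that there are no bad rings, and that $f(F_t)\neq f(F^1_t)$ or $g(F_t)\neq g(F^2_t)$. Tracing the disagreement backwards in time, we find $k=\lfloor r/(4\ell)\rfloor$ rings at strictly decreasing times in $[0,t]$. The first is at an edge on which $f$ or $g$ depends, and the edges of consecutive rings are within distance $2\ell$ of each other. The expected number of such sequences of rings is at most
\[
Cr^2\,\frac{(C\ell^2t)^k}{k!}\leq Cr^2\left(\frac{Ce\,\ell^2t}{k}\right)^k.
\]
Since $k$ is of order $r^{3/4}$, this is at most $Cr^2e^{-k}$ if $t$ is a sufficiently small constant multiple of $r^{1/4}$. For this choice of $t$ we have $\delta\leq C\exp(-cr^{1/4})$, and the lemma follows from \eqref{eq:covbound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
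Let $G$, $\xi$ and $f$ be as in the statement. Let $e_1,\ldots,e_N$ be the edges joining $\Lambda_{4r}$ to its complement, so that $N\leq36r$. Let $\mu_i$ be the measure $\P^\xi_{G,\beta}$ conditioned on $e_1,\ldots,e_i$ being closed. This is the arboreal gas on the graph with these edges deleted, so that \eqref{eq:finiteenergy} and Lemma~\ref{lem:cov} give
\[
|\mu_i(f)-\mu_{i-1}(f)|=\frac{\left|\Cov_{\mu_{i-1}}\left(f,\one(e_i\notin F)\right)\right|}{\mu_{i-1}(e_i\notin F)}\leq C\exp\left(-c\,r^{1/4}\right).
\]
No vertex of $\Lambda_{4r}$ is wired, so the restriction of $\mu_N$ to the edges of $\Lambda_{4r}$ is $\P_{\Lambda_{4r},\beta}$. Summing over $i$ and adjusting the constants, we obtain
\begin{equation}\label{eq:compare}
\left|\E^\xi_{G,\beta}f-\E_{\Lambda_{4r},\beta}f\right|\leq C\exp\left(-c\,r^{1/4}\right).
\end{equation}
Applying this with $G=\Lambda_n$ for $n\geq6r$, and letting $r$ grow, shows that $\E_{\Lambda_n,\beta}f$ is a Cauchy sequence for every local function $f$. Let $\P_\beta$ be the weak limit of the measures $\P_{\Lambda_n,\beta}$. Letting $n\to\infty$, we see that \eqref{eq:compare} also holds with $\E_\beta f$ in place of $\E^\xi_{G,\beta}f$. The theorem follows from the triangle inequality.
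\end{proof}

\section{Closing discussion and open problems}

\subsection{The correlation length}

One can think of $a_\ell$ as an upper bound on the effective value of $\beta$ at scale $\ell$. Proposition~\ref{prop:recursion} says that this quantity is halved when $\log\ell$ increases by a constant multiple of $1+a_\ell$. This is a crude, one-sided form of the perturbative prediction that the effective value of $\beta$ decreases linearly in $\log\ell$. The argument is one-sided because removing trees can only lower effective conductances. A lower bound on the correlation length would require showing that they are not lowered too quickly.

\begin{question}
Let $n(\beta)$ be the least $n$ for which $\P_\beta(0\conn(n,0))\leq1/2$. Is $\log n(\beta)$ bounded below by a constant multiple of $\beta$ for large $\beta$? Does $\beta^{-1}\log n(\beta)$ converge to $2\pi/3$?
\end{question}

\subsection{General observables}

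The exponent $1/4$ in Theorem~\ref{thm:limit} comes from our treatment of the non-local updates, and we do not expect it to be optimal.

\begin{question}
Do the covariances of all local functions decay exponentially under $\P_\beta$? Is the free energy of the arboreal gas on $\Z^2$ analytic on $(0,\infty)$?
\end{question}

\subsection{Higher dimensions}

Theorem~\ref{thm:cond} holds in every dimension, but when $d\geq3$ the conductance of an annulus grows with its radius and the recursion no longer contracts. Here too, the main need is for \emph{lower} bounds on the conductance of the graph spanned by the large trees. By the results of \cite{HH}, the number of infinite trees is determined by the wired uniform spanning forest of that graph. Sufficiently good control of its geometry would show that, for $d\geq5$, there are infinitely many infinite trees whenever there are any, as is the case for the uniform spanning forest \cite{Pem}.

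\end{document}
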